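\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Fam}{\mathcal F_\ell}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Rea}{Re}

\title[A short proof of non-vanishing]{A short proof of non-vanishing for
cubic, quartic and sextic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Hong proved that a proportion exceeding $e^{-e^{53}}$ of the central
values are nonzero in the non-Kummer families of cubic, quartic and
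sextic Dirichlet $L$-functions over $\F_q[T]$. We give a short proof
that raises the proportion to $1/64$ and applies to every order
$\ell\ge3$ coprime to $q$. We majorize the indicator of vanishing by a
sum of squares, and compute its average from the first three moments of
sums over primes. The analytic input is Weil's theorem. No Gauss sums,
mollifiers or moments of central values are used.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

In a natural family of Dirichlet characters, one expects
$L(1/2,\chi)\ne0$ for almost every $\chi$. There are two standard ways to
prove this for a positive proportion of the family: one can compare
mollified moments of the central values, or bound the average number of
zeros near the central point. For characters of a fixed order
$\ell\ge3$, both have required cancellation among Gauss sums of order
$\ell$.

For all primitive characters to a large integer modulus, the first method
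gave the proportion $1/3$ of Iwaniec and Sarnak~\cite{IS99}. Durkan and
Pearce-Crump~\cite{DP26} have now reached $3/8$. For cubic and quartic
characters over $\mathbb Q$, Gao and Zhao~\cite{GZ22} obtained a positive
proportion assuming the generalized Riemann hypothesis. Over number
fields with enough roots of unity, unconditional results are due to David,
de Faveri, Dunn, and Stucky~\cite{DdFDS} for order three, to Castillo, de
Faveri, and Dunn~\cite{CdFD} for order four, and to Diaconu, Ion,
Pa\c{s}ol, and Popa~\cite{DIPP} for general order.

Over function fields, quadratic characters satisfy non-vanishing with
density one, by the $2$-adic work of Koymans, Pagano, and
Shusterman~\cite{KPS} and of Shen~\cite{Shen}. For $\ell\ge3$ the
symmetry type is unitary; see Lin~\cite{Lin} for $\ell=3,4,6$. In that
case the one-level density with Fourier support in $(-1,1)$ just fails to
give a positive proportion. David, Florea, and Lal\'in~\cite{DFL25}
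enlarged the support for a thin family with $q\equiv1\pmod{2\ell}$, using
metaplectic Gauss series and a large sieve.

In the non-Kummer setting, where $\F_q$ does not contain the $\ell$th
roots of unity, the same authors~\cite{DFL21} obtained the proportion
$0.4718e^{-e^{182}}$ for cubic characters. Hong~\cite{Hong} improved this
to $e^{-e^{53}}$ and treated orders four and six. Hong's proof evaluates
twisted first moments through Gauss series and, for the two new orders,
analytic continuation in two variables. It then controls a mollifier on
a hierarchy of exceptional sets. We prove Hong's non-vanishing theorem
without these steps, and with a larger constant.

The families of \cite{Hong} are as follows. Let $\ell\in\{3,4,6\}$, and
let $q\equiv-1\pmod\ell$ be an odd prime power. Then
$\mathcal C_\ell(g)$ consists of the primitive Dirichlet characters
$\chi$ of $\F_q[T]$ that have exact order $\ell$, define a cyclic
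extension of genus $g$, and satisfy
\begin{equation}\label{intro:conductor}
 \cond(\chi^j)=\cond(\chi)\qquad\text{for every proper divisor $j$ of $\ell$}.
\end{equation}
For $\ell=3$ this condition is empty. We write $L_q(s,\chi)$ for the
$L$-function of $\chi$, put $|f|=q^{\deg f}$, and reserve the letter $P$
for primes, meaning monic irreducible polynomials of $\F_q[T]$.

\subsection{Main results}

The constant in \cite[Theorem~1.1]{Hong} involves the Euler product
\begin{equation}\label{intro:arithmetic}
 A_{\ell,q,G}=\prod_P\Bigl(1+\rho_P\sum_{k\ge1}
       \frac{d_{\ell k}}{|P|^{\ell k/2}}\Bigr),
 \qquad
 \sum_{v\ge0}d_vx^v=\exp\Bigl(\sum_{v\ge3}\frac{x^v}{v}\Bigr),
\end{equation}
where $\rho_P=1$ if $\deg P$ is odd and $\rho_P=(1+2/|P|)^{-1}$
otherwise. Deleting $1/64$ from the chain of inequalities below gives
exactly that theorem.

\begin{theorem}\label{thm:main}
For $\ell\in\{3,4,6\}$ and every fixed odd prime power
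$q\equiv-1\pmod\ell$,
\begin{equation}\label{intro:main}
\begin{split}
 \liminf_{\substack{g\to\infty\\ \ell-1\mid g}}
 \frac{\#\{\chi\in\mathcal C_\ell(g):L_q(1/2,\chi)\ne0\}}
      {|\mathcal C_\ell(g)|}
 &\ge\frac1{64}\\
 &>\frac{A_{\ell,q,G}}{2e^{e^{52}+3}}
 >\frac1{2e^{e^{52}+3}}>e^{-e^{53}}.
\end{split}
\end{equation}
\end{theorem}

It costs nothing to treat all orders together. For any prime power $q$
and any $\ell\ge3$ coprime to $q$, put
\begin{equation}\label{intro:family}
 \Fam(n)=\Biggl\{\prod_{P\mid C}\chi_P:
 \begin{array}{l}
 C\text{ monic and square-free of degree }n,\\
 \chi_P\text{ a character modulo $P$ of exact order }\ell
 \end{array}\Biggr\}.
\end{equation}
This set is nonempty precisely when $\ell\mid q^n-1$. We check in
Lemma~\ref{lem:family} that each $\mathcal C_\ell(g)$ is one of these
sets.

\begin{theorem}\label{thm:general}
For every fixed prime power $q$ and every fixed $\ell\ge3$ coprime to $q$,
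\[
 \liminf_{\substack{n\to\infty\\ \ell\mid q^n-1}}
 \frac{\#\{\chi\in\Fam(n):L_q(1/2,\chi)\ne0\}}{|\Fam(n)|}\ge\frac1{64}.
\]
\end{theorem}

When $\ell$ is prime, $\Fam(n)$ contains all primitive characters of
order $\ell$ and conductor degree $n$. The twisted first-moment formulas
\cite[Theorem~1.2]{Hong}, which are an ingredient of Hong's proof, are
neither used nor reproved here.

\subsection{Method of proof}

Describe the zeros of $L_q(s,\chi)$ on the critical line by angles
$\theta_j$, so that the central point is $\theta=0$. Let $U$ be a
Dirichlet kernel of degree slightly less than $n/2$, normalized by
$U(0)=1$. The sum $\sum_jU(\theta_j)^2$ is at least one when
$L_q(1/2,\chi)=0$. This is the usual Fej\'er kernel bound, as in Iwaniec,
Luo, and Sarnak~\cite{ILS}. Its average over the family is slightly more
than one, so it gives nothing.

The way past this is suggested by the case of equality. If almost all
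central values vanished, the other low zeros would have to lie near the
zeros of $U$. For a wider kernel $V$ with $V(0)=1$, the sum
$\sum_jU(\theta_j)V(\theta_j)$ would then be nearly constant. However,
this sum has a nonzero correlation with a certain real sum $Y=Y(\chi)$
over primes. We exploit the correlation by letting the test function
depend on $\chi$. Set
\[
 W=\sum_j\bigl(8U(\theta_j)+YV(\theta_j)\bigr)^2+2(4-Y)^2.
\]
Always $W\ge0$, and a central zero forces $W\ge96+3Y^2$. We show that the
average of $W$ can be made arbitrarily close to
$94.5=96\cdot\frac{63}{64}$. The calculation involves products of at most
three prime sums, of total length less than $n$. In this range Weil's
theorem disposes of all off-diagonal terms.

The moment calculation is of a standard kind. It is a low-order instance
of the mock-Gaussian behavior found by Hughes and Rudnick~\cite{HR03},
whose random-matrix model goes back to Diaconis and
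Shahshahani~\cite{DS94}; see Meisner~\cite{Meisner} for higher-order
characters over $\F_q[T]$. Hughes and Miller~\cite{HM07} used centered
moments to bound the frequency of high orders of vanishing.
Radziwi\l\l{} and Soundararajan~\cite{RS24} weighted the one-level
density by powers of short prime sums. The motivation above is related to
the work of Lagarias and Rodgers~\cite{LR21}, who used band-limited
interpolation and moment inequalities to limit how well a point process
on a lattice can imitate the sine process. The contribution of this paper
is the majorant $W$, which we have not found in earlier work. It gives a
positive proportion without enlarging the Fourier support.

Section~\ref{sec:prelim} states Weil's theorem and deduces the one
character average we need. Section~\ref{sec:moments} computes the moments.
Theorem~\ref{thm:general} is proved in Section~\ref{sec:majorant}, and
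Theorem~\ref{thm:main} in Section~\ref{sec:cases}.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:majorant}, $q$ and $\ell$ are as in
Theorem~\ref{thm:general}, and $n$ is large with $\ell\mid q^n-1$.
Implied constants may depend on $q$ and $\ell$.

\subsection{Notation and the family}

We write $\E$ for the average over $\chi\in\Fam(n)$. A character in
\eqref{intro:family} is primitive of conductor $C$, and it determines its
components $\chi_P$. Since $\ell\ge3$, the character $\chi^2$ is also
primitive of conductor $C$. Characters are extended by zero to nonunits,
so that $\overline{\chi(f)}=\chi(f^{\ell-1})$ for every $f$.

Let $\pi_q(k)$ be the number of primes of degree $k$. At most
$\sum_{1\le i\le k/2}q^i\le2q^{k/2}$ elements of $\F_{q^k}$ have degree less
than $k$ over $\F_q$. Hence
\begin{equation}\label{eq:primes}
 0\le q^k-k\pi_q(k)=\sum_{i\mid k,\ i<k}i\pi_q(i)\le2q^{k/2}.
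\end{equation}
Every prime of degree $n$ carries a character of exact order $\ell$.
Thus
\begin{equation}\label{eq:count}
 |\Fam(n)|\ge\pi_q(n)\gg q^n/n,
\end{equation}
and we need nothing more about the size of the family.

\subsection{Weil's theorem}

We use the Riemann hypothesis for curves~\cite{Weil} in two standard
forms. First, let $\chi$ be primitive with conductor of degree $n\ge1$,
and put $u=q^{-s}$. Then
\begin{equation}\label{eq:zeros}
 L_q(s,\chi)=(1-u)^\lambda
 \prod_{j=1}^{n-1-\lambda}\bigl(1-q^{1/2}e^{i\theta_j}u\bigr),
 \qquad\theta_j\in\mathbb R/2\pi\mathbb Z,
\end{equation}
where $\lambda=1$ if $\chi$ is trivial on $\F_q^\times$ and $\lambda=0$
otherwise; see \cite[Chapters~4 and~9]{Rosen}. In particular,
$L_q(1/2,\chi)=0$ if and only if some $\theta_j$ is zero. Comparing
logarithmic derivatives in \eqref{eq:zeros} and in the Euler product gives
\begin{equation}\label{eq:trace}
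 \sum_{\substack{P,\ v\ge1\\ v\deg P=k}}\chi(P)^v\deg P
 =-\lambda-q^{k/2}\sum_je^{ik\theta_j}\qquad(k\ge1).
\end{equation}
Together with \eqref{eq:primes}, this implies
\begin{equation}\label{eq:prime-bound}
 \Bigl|k\sum_{\deg P=k}\chi(P)\Bigr|\le\min\bigl(q^k,(n+1)q^{k/2}\bigr).
\end{equation}

Second, let $\psi$ be a character of $\F_{q^k}^\times$ of exact order
$\ell$, with $\psi(0)=0$. If $h\in\F_{q^k}[T]$ is monic and is not an
$\ell$th power, then by \cite[Theorem~5.41]{LN},
\begin{equation}\label{eq:weil}
 \Bigl|\sum_{x\in\F_{q^k}}\psi(h(x))\Bigr|\le(\deg h-1)q^{k/2}.
\end{equation}

\subsection{Averages of character values}

The next proof is the classical passage from the Riemann hypothesis to
the Lindel\"of bound, applied directly to the Euler product of the family.

\begin{lemma}\label{lem:average}
Let $h\in\F_q[T]$ be monic, not an $\ell$th power, and of degree at most
$\ell n$. For every $\varepsilon>0$,
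\[
 \E\,\chi(h)\ll_\varepsilon q^{-(1/2-\varepsilon)n}.
\]
\end{lemma}
\begin{proof}
We may assume $\varepsilon<1$. Let $a_P$ be the sum of $\chi_P(h)$ over
the characters $\chi_P$ modulo $P$ of exact order $\ell$, so that
$|a_P|\le\ell$. Put $b_k=\sum_{\deg P=k}a_P$. By \eqref{intro:family},
$\sum_{\chi\in\Fam(n)}\chi(h)$ is the coefficient of $u^n$ in
\begin{equation}\label{eq:euler}
 \prod_P\bigl(1+a_Pu^{\deg P}\bigr)
 =\exp\Bigl(\sum_{k\ge1}b_ku^k\Bigr)
  \prod_P\bigl(1+a_Pu^{\deg P}\bigr)e^{-a_Pu^{\deg P}}
 \qquad(|u|<1/q).
\end{equation}
Each factor of the last product is $1+O(|u|^{2\deg P})$. That product is
therefore holomorphic for $|u|<q^{-1/2}$, and is $O_\varepsilon(1)$ for
$|u|\le q^{-1/2-\varepsilon}$.

If $\deg P=k$, evaluation at any of the $k$ roots of $P$ identifies
$\F_q[T]/(P)$ with $\F_{q^k}$. Hence
\[
 kb_k=\sum_\psi\ \sum_{\substack{x\in\F_{q^k}\\ \F_q(x)=\F_{q^k}}}\psi(h(x)),
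\]
where $\psi$ runs over the characters of $\F_{q^k}^\times$ of exact order
$\ell$. Primes are separable, so $h$ is not an $\ell$th power in
$\F_{q^k}[T]$. By \eqref{eq:weil} and \eqref{eq:primes},
\[
 b_k\ll\min(q^k,nq^{k/2})
 \le(q^k)^\varepsilon(nq^{k/2})^{1-\varepsilon}
 =n^{1-\varepsilon}q^{(1+\varepsilon)k/2}.
\]
Thus the right side of \eqref{eq:euler} is holomorphic for
$|u|<q^{-(1+\varepsilon)/2}$, and its modulus is at most
$\exp(O_\varepsilon(n^{1-\varepsilon}))$ on $|u|=q^{-1/2-\varepsilon}$.
Cauchy's estimate and \eqref{eq:count} give
\[
 \E\,\chi(h)\ll nq^{-n}q^{(1/2+\varepsilon)n}
     \exp\bigl(O_\varepsilon(n^{1-\varepsilon})\bigr)
 \ll_\varepsilon q^{-(1/2-2\varepsilon)n}.
\]
Replacing $\varepsilon$ by $\varepsilon/2$ finishes the proof.
\end{proof}

\section{Moments of prime sums}\label{sec:moments}

\subsection{The explicit formula}

By a \emph{test polynomial} we mean a trigonometric polynomial
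$\phi(\theta)=\sum_k\wh\phi(k)e^{ik\theta}$, independent of $\chi$, whose
coefficients are real and satisfy
\[
 \wh\phi(-k)=\wh\phi(k),\qquad|\wh\phi(k)|\le10/n.
\]
It defines two real functions on $\Fam(n)$:
\begin{equation}\label{eq:ZS}
 Z(\phi)=\sum_j\phi(\theta_j),\qquad
 S(\phi)=\sum_P\frac{\wh\phi(\deg P)\deg P}{|P|^{1/2}}
          \bigl(\chi(P)+\overline{\chi(P)}\bigr).
\end{equation}

\begin{lemma}\label{lem:explicit}
Uniformly in the test polynomial $\phi$ and in $\chi\in\Fam(n)$,
\[
 Z(\phi)=n\wh\phi(0)-S(\phi)+O\Bigl(\frac{\log n}{n}\Bigr).
\]
\end{lemma}
\begin{proof}
Expand $\phi$ and apply \eqref{eq:trace} to each positive frequency. This
gives
\[
 Z(\phi)=n\wh\phi(0)
 -2\Rea\sum_{v\ge1}\sum_P
   \frac{\wh\phi(v\deg P)\deg P}{|P|^{v/2}}\chi(P)^v+O(1/n).
\]
The terms with $v=1$ give $-S(\phi)$. Those with $v\ge3$ give $O(1/n)$,
because $\sum_P\sum_{v\ge3}|P|^{-v/2}\deg P$ converges. For $v=2$, apply
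\eqref{eq:prime-bound} to the primitive character $\chi^2$. The
contribution is
\[
 \ll\frac1n\sum_{k\ge1}\min(1,nq^{-k/2})\ll\frac{\log n}n.\qedhere
\]
\end{proof}

\subsection{The first three moments}

\begin{proposition}\label{prop:moments}
Fix $0<\eta<1$ and $r\in\{1,2,3\}$. Let $\phi_1,\dots,\phi_r$ be test
polynomials whose degrees sum to at most $(1-\eta)n$. Then
\[
 \E\prod_{i=1}^rS(\phi_i)=O_\eta(1/n)+
 \begin{cases}
 \displaystyle2\sum_{k\ge1}k\,\wh\phi_1(k)\wh\phi_2(k),&r=2,\\
 0,&r=1,3.
 \end{cases}
\]
\end{proposition}
\begin{proof}
Put $w_i(P)=\wh\phi_i(\deg P)|P|^{-1/2}\deg P$. The left side equals
\[
 \sum_{P_1,\dots,P_r}w_1(P_1)\cdots w_r(P_r)
 \sum_{e_1,\dots,e_r\in\{1,\ell-1\}}\E\,\chi(h),
 \qquad h=P_1^{e_1}\cdots P_r^{e_r}.
\]
Every term of nonzero weight has $\deg h\le\ell n$. By \eqref{eq:primes},
$\sum_P|w_i(P)|\ll q^{(\deg\phi_i)/2}$. Lemma~\ref{lem:average} with
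$\varepsilon=\eta/4$ therefore shows that the terms in which $h$ is not an
$\ell$th power contribute
\[
 \ll_\eta q^{(1-\eta)n/2}q^{-(1/2-\eta/4)n}=q^{-\eta n/4}.
\]

If $h$ is an $\ell$th power, no prime occurs exactly once in the list
$P_1,\dots,P_r$. This is impossible for $r=1$, and for $r=2,3$ it forces
all the $P_i$ to be equal. For $r=3$ these terms contribute
\[
 \ll n^{-3}\sum_P(\deg P)^3|P|^{-3/2}\ll n^{-3}.
\]
For $r=2$ we must have $\{e_1,e_2\}=\{1,\ell-1\}$, since $\ell\ge3$. The
contribution is then
\[
 2\,\E\sum_Pw_1(P)w_2(P)|\chi(P)|^2.
\]
For each $\chi$ we have $|\chi(P)|=1$ with at most $n$ exceptions, and
$w_1(P)w_2(P)\ll n^{-2}$ for every $P$. Deleting the factor $|\chi(P)|^2$
thus costs $O(1/n)$. Finally, \eqref{eq:primes} gives
\[
 \sum_{\deg P=k}w_1(P)w_2(P)
 =k\,\wh\phi_1(k)\wh\phi_2(k)+O(n^{-2}kq^{-k/2}),
\]
and we sum over $k$.
\end{proof}

\section{Majorant}\label{sec:majorant}

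\subsection{Parameters and the pointwise bound}

Fix $0<\eta<1/2$, and put
\[
 K=\lfloor(1-\eta)n/8\rfloor,\qquad
 \kappa=\frac1{1-\eta}=\lim_{n\to\infty}\frac n{8K}.
\]
Let $D_M(\theta)=(2M+1)^{-1}\sum_{|k|\le M}e^{ik\theta}$. This function is
real and even, with $D_M(0)=1$. Define
\begin{equation}\label{eq:W}
 \begin{gathered}
 U=D_{4K},\qquad V=D_K,\qquad Y=S(D_{3K}),\\
 W=\sum_j\bigl(8U(\theta_j)+YV(\theta_j)\bigr)^2+2(4-Y)^2.
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:pointwise}
For every $\chi\in\Fam(n)$ we have $W\ge0$. If $L_q(1/2,\chi)=0$, then
$W\ge96$.
\end{lemma}
\begin{proof}
All quantities being squared are real. If some $\theta_j$ is zero,
keeping only that term of the sum gives
$W\ge(8+Y)^2+2(4-Y)^2=96+3Y^2$.
\end{proof}

\subsection{The average of the majorant}

\begin{proposition}\label{prop:W}
As $n\to\infty$ with $\eta$ fixed, $\E\,W\to65\kappa+59/2$.
\end{proposition}
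\begin{proof}
Expanding the squares in \eqref{eq:W}, we obtain
\begin{equation}\label{eq:W-expanded}
 W=64Z(U^2)+16YZ(UV)+Y^2Z(V^2)+32-16Y+2Y^2.
\end{equation}
For $M\ge M'$, the $k$th Fourier coefficient of $D_MD_{M'}$ lies between
$0$ and $1/(2M+1)$, and it equals $1/(2M+1)$ when $|k|\le M-M'$. Hence,
for large $n$, the functions $D_{3K}$, $U^2$, $UV$ and $V^2$ are test
polynomials, of degrees $3K$, $8K$, $5K$ and $2K$. By
Lemma~\ref{lem:explicit}, uniformly in $\chi$,
\begin{equation}\label{eq:three-sums}
 \begin{aligned}
 Z(U^2)&=\kappa-S(U^2)+o(1),\\
 Z(UV)&=\kappa-S(UV)+o(1),\\
 Z(V^2)&=4\kappa-S(V^2)+o(1).
 \end{aligned}
\end{equation}

Each of $Y$, $Y^2$, $S(U^2)$, $YS(UV)$ and $Y^2S(V^2)$ is a product of at
most three prime sums, of total degree at most $8K\le(1-\eta)n$.
Proposition~\ref{prop:moments} with $r=1,3$ shows that $\E\,Y$,
$\E\,S(U^2)$ and $\E[Y^2S(V^2)]$ tend to zero. The $k$th coefficient of
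$UV$ is $1/(8K+1)$ for $|k|\le3K$, so the case $r=2$ gives
\begin{align*}
 \E\,Y^2&=\frac{3K(3K+1)}{(6K+1)^2}+o(1)\longrightarrow\frac14,\\
 \E[YS(UV)]&=\frac{3K(3K+1)}{(6K+1)(8K+1)}+o(1)\longrightarrow\frac3{16}.
\end{align*}
In particular, $\E\,Y^2$ and $\E|Y|$ are bounded. The errors in
\eqref{eq:three-sums} therefore still have average $o(1)$ after
multiplication by $Y$ or $Y^2$, and
\[
 \E\,Z(U^2)\to\kappa,\qquad
 \E[YZ(UV)]\to-\frac3{16},\qquad
 \E[Y^2Z(V^2)]\to\kappa.
\]
By \eqref{eq:W-expanded}, $\E\,W\to64\kappa-3+\kappa+32+\frac12$.
\end{proof}

\subsection{The non-vanishing proportion}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Lemma~\ref{lem:pointwise} and Proposition~\ref{prop:W} give
\[
 \limsup_{\substack{n\to\infty\\ \ell\mid q^n-1}}
 \frac{\#\{\chi\in\Fam(n):L_q(1/2,\chi)=0\}}{|\Fam(n)|}
 \le\frac1{96}\Bigl(\frac{65}{1-\eta}+\frac{59}2\Bigr).
\]
The left side does not depend on $\eta$. As $\eta\to0$, the right side
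tends to $189/192=63/64$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:general} also holds at any point $1/2+it$ with $t$ real.
In Sections~\ref{sec:moments} and~\ref{sec:majorant}, replace $\chi(P)$
by $\chi(P)|P|^{-it}$ and $\theta_j$ by $\theta_j-t\log q$. The new
factors have modulus one and depend only on degrees, so no error estimate
changes. They cancel in the main term of Proposition~\ref{prop:moments}.
\end{remark}

\section{Cubic, quartic and sextic cases}\label{sec:cases}

Now let $\ell\in\{3,4,6\}$, and let $q\equiv-1\pmod\ell$ be an odd prime
power. It remains to identify the family and to compare the constants.

\begin{lemma}\label{lem:family}
If $g=(\ell-1)(m-1)$ with $m\ge1$ an integer, then
$\mathcal C_\ell(g)=\Fam(2m)$.
\end{lemma}
\begin{proof}
The kernel of $(\F_q[T]/(P^a))^\times\to(\F_q[T]/(P))^\times$ has order a
power of $q$, which is coprime to $\ell$. A primitive character $\chi$ of
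order $\ell$ therefore has a square-free conductor $C$, and
$\chi=\prod_{P\mid C}\chi_P$. A prime $P\mid C$ divides $\cond(\chi^j)$
exactly when $\chi_P^j$ is nontrivial. Thus \eqref{intro:conductor} holds
if and only if every $\chi_P$ has exact order $\ell$, that is,
$\chi\in\Fam(\deg C)$.

For such a character, each $P\mid C$ satisfies $\ell\mid q^{\deg P}-1$, so
$\deg P$ is even. The index of $\F_q^\times$ in the cyclic group
$(\F_q[T]/(P))^\times$ is then divisible by $q+1$, and hence by $\ell$. It
follows that $\chi$ is trivial on $\F_q^\times$, so the associated
extension is unramified at infinity. It is totally and tamely ramified at
the primes dividing $C$, and unramified elsewhere. By the
Riemann--Hurwitz formula, its genus $g_\chi$ satisfies
\[
 2g_\chi-2=-2\ell+(\ell-1)\deg C.
\]
Hence $g_\chi=g$ if and only if $\deg C=2m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
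Since $\ell\mid q^{2m}-1$ for every $m$, the first inequality in
\eqref{intro:main} follows from Theorem~\ref{thm:general} and
Lemma~\ref{lem:family}.

For the others, compare the power series in \eqref{intro:arithmetic} with
$\exp(\sum_{v\ge1}x^v/v)=1/(1-x)$. This shows that $0\le d_v\le1$. Also
$d_\ell\ge1/\ell$ and $0<\rho_P\le1$. Therefore
\[
 1<A_{\ell,q,G}\le\prod_P\bigl(1-|P|^{-\ell/2}\bigr)^{-1}
 =\frac1{1-q^{1-\ell/2}}\le\frac1{1-3^{-1/2}}<3.
\]
The remaining inequalities now follow from
$192<2e^{e^{52}+3}<e^{e^{53}}$.
\end{proof}

\end{document}
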